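\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ddc}{dd^c}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Uc}{\mathscr{U}}

\title{Cohomologically hyperbolic maps\\ without measure of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit cubic polynomial maps of $\C^3$, with dynamical degrees
$1,3,9,3$, which have no invariant measure of entropy $\log 9$ on any
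smooth birational model. This disproves Guedj's conjecture on
cohomologically hyperbolic maps in every dimension $k\geq 3$. The proof
follows the potentials of the Green currents along a holomorphic
deformation passing through automorphisms of rational surfaces. We also
obtain birational counterexamples in dimension 4, and cohomologically
hyperbolic maps for which the sequence defining the main Green current
diverges.
\end{abstract}

\noindent
{\bf AMS classification :} 37F80, 32H50, 32U40, 37A35.

\noindent
{\bf Key-words :} dynamical degree, entropy, Green current,
super-potential, structural disc.

\tableofcontents

\section{Introduction}

Let $f$ be a dominant rational self-map of a projective manifold of
dimension $k$, with dynamical degrees $d_0,\ldots,d_k$. The entropy of an
invariant measure is at most $\log\max d_s$ \cite{DS05}. This paper is
about whether the bound is attained.

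The map is {\it cohomologically hyperbolic} if one degree $d_p$ is
strictly larger than all the others. Guedj conjectured that such a map
has a canonical invariant probability measure, with no mass on
hypersurfaces and of entropy $\log d_p$. This measure should moreover be
mixing and hyperbolic, and should describe the distribution of periodic
points \cite{G1,G3}.

A measure of entropy $\log d_p$ is known to exist when $p=k$
\cite{G2,DNT}, for automorphisms with simple action on cohomology
\cite{Cantat,DS10,dTD}, and for generic birational maps of $\P^k$
\cite{dTV}. On surfaces it exists under an energy condition
\cite{BD,Dujardin,DDG}, which holds for birational maps defined over a
number field \cite{JR}. See also the survey \cite{DS17} and the recent
preprint \cite{LZ}. The examples with an entropy defect given in
\cite{G1} are not cohomologically hyperbolic.

We show that the existence statement in the conjecture is false. Consider
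the homogeneous polynomial map of $\C^3$
$$f_c(x,y,z):=\big(y^3,\ (cy-x)y^2+z^3,\ y^2z\big),
\qquad c=2\cos\pi\theta,\quad 0<\theta<1.$$
We say that $c$ is {\it of Liouville type} if $\theta$ is irrational and
\begin{equation}\label{eq_liouville}
|\theta-j/n|<\exp\big(-\exp(4^n)\big)
\end{equation}
for infinitely many irreducible fractions $j/n$. These parameters form a
dense $G_\delta$ subset of $(-2,2)$.

\medskip\noindent
{\bf Theorem A.} {\it For $\theta$ irrational, the dynamical degrees of
$f_c$ are $1,3,9,3$.
\begin{enumerate}
\item If $c$ is of Liouville type, then on any smooth projective
birational model of $f_c$, every invariant probability measure has
entropy strictly smaller than $\log 9$.
\item For $c$ in a dense $G_\delta$ subset of $(-2,2)$, the supremum of
the entropies of the invariant probability measures of $f_c$ in $\C^3$
is $\log 9$.
\item For $c\in(-2,2)$ outside a polar set, $f_c$ has an invariant
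probability measure of entropy $\log 9$.
\end{enumerate}}

\noindent
So, for $c$ generic in the sense of Baire, the topological entropy is
$\log 9$ and there is no measure of maximal entropy. Products give
counterexamples in every dimension $k\geq 3$. Corollary
\ref{cor_birational} gives birational ones in dimension 4. We do not
decide the conjecture for surfaces, nor for maps over number fields.

The map $f_c$ induces on $\P^2$ the birational map
$$g_c(x,y)=\big(y,\ cy-x+y^{-2}\big).$$
For $c=1$ this is the map of Hietarinta-Viallet \cite{HV}, and the family
was studied by Bedford-Kim \cite{BK}. Let $u_c$ denote the
quasi-potential of the Green current of $g_c$. The first assertion of
Theorem A comes from the following result.

\medskip\noindent
{\bf Theorem B.} {\it Assume that $c$ is of Liouville type. If $\nu$ is
an ergodic invariant probability measure of $g_c$ such that $u_c$ is
finite $\nu$-almost everywhere, then $h(\nu)<\log 3$.}

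\medskip

The use of a Liouville rotation on an invariant curve to produce singular
Green functions goes back to Favre \cite{Favre}. The closest earlier
result is due to Buff \cite{Buff}, who constructed in this way rational
maps whose Green current is carried by a pluripolar set. That property
obstructs the usual construction of the equilibrium measure, but it gives
no bound on the entropy of an arbitrary invariant measure. The new points
here are such a bound, and the passage to $\C^3$, where only measures
with $u_c$ finite can be lifted.

The usual construction starts with the Green current of bidegree $(p,p)$,
obtained as a limit of normalized pull-backs. This step can fail too. Let
$\omega$, $\omega'$ be the Fubini-Study forms of $\P^2$, $\P^1$.

\medskip\noindent
{\bf Theorem C.} {\it There are $c\in(-2,2)$ and real linear forms
$\ell_1,\ell_2$ on $\C^3$ such that the rational self-map of
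$\P^2\times\P^1$
$$\Phi(q,w):=\Big(g_c(q),\ {\ell_1(q)\over\ell_2(q)}\,w^2\Big)$$
has dynamical degrees $1,3,6,2$, the currents
$S_m:=(\Phi^m)^*\big((\omega+\omega')^2\big)$ have mass comparable to
$6^m$, and the sequence $S_m/\|S_m\|$ does not converge.}

\medskip

Our method has a parallel in the work of Dinh-Sibony on super-potentials
\cite{DS10}. They place a current in a holomorphic family, called a
structural line. Comparing two members at distance $\delta$ brings a term
of size $\log(1/\delta)$ into the super-potentials, while pulling back
divides the super-potentials by an exponential factor. For an
automorphism the exponential factor always prevails, and this gives the
uniqueness of Green currents \cite[Th. 3.2.6 and 4.3.1]{DS10}.

We use a similar balance twice, in bidegree $(1,1)$, where super-potentials
amount to quasi-potentials. First we move from a parameter $c_0$ with
rational angle to $c$. Under (\ref{eq_liouville}) the logarithm prevails,
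and $u_c$ inherits the poles of $u_{c_0}$ down to a large depth. We then
remove these approximate poles from an arbitrary pull-back. This lowers
its mass and enlarges its potential. Now the exponential factor prevails:
further pull-backs erase the enlargement, so the operation can be
repeated along an orbit. The mass lost at each repetition becomes a loss
of entropy.

Section \ref{section_background} collects the results that we use. The
deformation and the loss of mass are in Section \ref{section_disc}.
Theorems A and B are proved in Section \ref{section_entropy}, and Theorem
C in Section \ref{section_green}.

\medskip\noindent
{\bf Main notations and conventions.} We use
$\ddc={i\over\pi}\partial\overline\partial$, and the Fubini-Study forms
have mass 1. Points of $\C^3$ are denoted by $\xi=(x,y,z)$ and points of
$\P^2$ by $q=[\xi]$. The entropy of a measure $\nu$ is $h(\nu)$. A
parameter $c=2\cos(\pi j/n)$, with $0<j<n$ coprime, is {\it resonant of
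order $n$}. From Section \ref{section_disc} on, $f_c$ is replaced by the
linearly conjugate map ${1\over 9}f_c$, so that
$\|f_c(\xi)\|\leq\|\xi\|^3$ for all complex $c$ with $|c|\leq 3$. We drop
the index $c$ when it is fixed.

\section{Background on entropy and currents}\label{section_background}

The facts gathered in this section are known. General references are
\cite{Demailly,G3,KH,Sibony}.

\subsection{Dynamical degrees and entropy}

\noindent
$\bullet$ {\bf Dynamical degrees.} They are birational invariants
\cite{DS05}. If $f$ is semi-conjugate to $g$ by a dominant rational map
$\pi$, then by Dinh-Nguy\^en \cite{DN}
\begin{equation}\label{eq_product}
d_p(f)=\max_s\, d_s(g)\,d_{p-s}(f|\pi),
\end{equation}
where $d_s(f|\pi)$ are the dynamical degrees along the fibers.

\medskip\noindent
$\bullet$ {\bf Invariant measures.} An {\it invariant measure} of $f$ is
a probability measure $\nu$ with no mass on the indeterminacy set and
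such that $f_*\nu=\nu$. Its entropy is the average of the entropies of
its ergodic components. If $h_t(f)$ is the topological entropy, we have
\cite{DS05,G1}
\begin{equation}\label{eq_upper}
h(\nu)\leq h_t(f)\leq\log\max_s d_s(f).
\end{equation}

Two points are {\it $(n,\epsilon)$-separated} if their images by some
$f^i$, $0\leq i\leq n$, are at distance at least $\epsilon$. Let $\nu$ be
ergodic. For $n$ in an infinite set of integers, let $Y_n$ be a set of
points with well-defined orbit such that $\nu(Y_n)\geq 1/2$. Let
$s_n(\epsilon)$ be the maximal cardinality of an $(n,\epsilon)$-separated
subset of $Y_n$. Katok's entropy formula \cite{Katok}, applied to the
shift on the space of sequences, gives
\begin{equation}\label{eq_katok}
h(\nu)\leq\sup_{\epsilon>0}\ \limsup_{n\to\infty}{1\over n}\log s_n(\epsilon).
\end{equation}

\noindent
$\bullet$ {\bf Torus extensions.} Let $\alpha$ be a surjective
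endomorphism of a compact torus. Consider a measurable skew-product
$(q,s)\mapsto(g(q),\tau(q)\alpha(s))$, with $\tau$ valued in the torus.
If $\nu$ is invariant with projection $\overline\nu$, then
\begin{equation}\label{eq_skew}
h(\nu)\leq h(\overline\nu)+h_t(\alpha),
\end{equation}
with equality when $\nu$ is the product of $\overline\nu$ and the Haar
measure. This follows from the Abramov-Rokhlin formula and the relative
variational principle \cite{KL}, since the fiberwise Bowen distances are
those of $\alpha$.

\medskip\noindent
$\bullet$ {\bf Horseshoes.} The following form of Katok's theorem is only
needed for the second assertion of Theorem A. See \cite{Katok},
\cite[Supplement]{KH}, and \cite{ACW} for arbitrary dimension.

\begin{theorem}\label{th_katok}
Let $\varphi$ be a smooth diffeomorphism of a compact manifold and $\mu$
an ergodic hyperbolic measure of positive entropy. There is $\chi>0$ with
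the following property. If $\mu(Y)>0$ and $\epsilon>0$, there are an
integer $m$ and a compact invariant hyperbolic set $\Lambda$ of entropy
larger than $h(\mu)-\epsilon$, such that every point of $\Lambda$ is
within $\epsilon e^{-\chi\min(i,m-i)}$ of a point $\varphi^i(q)$ with
$0\leq i\leq m$ and $q,\varphi^m(q)\in Y$.
\end{theorem}

The last property comes from the construction of $\Lambda$. Its orbits
shadow exponentially the concatenations of finitely many orbit segments.
These segments begin and end in a small piece of a Pesin set, which may
be taken inside $Y$.

\subsection{Quasi-potentials and super-potentials}

\noindent
$\bullet$ {\bf Quasi-potentials.} A positive closed $(1,1)$-current of
mass 1 on $\P^2$ can be written $S=\omega+\ddc v$, with $v$ an
$\omega$-p.s.h. function. There is an absolute constant $C_1$ such that
\begin{equation}\label{eq_mean}
\max v\leq\int v\,\omega^2+C_1.
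\end{equation}
Up to normalization, the super-potential of $S$ is the function
$\Uc_S(\nu)=\int v\,d\nu$ on probability measures. We will work with its
values $v(q)$ on Dirac masses. If $v_t(q)$ is jointly $\omega$-p.s.h. for
$t$ in a disc, the currents $\omega+\ddc v_t$ form a {\it structural
disc} in the sense of \cite{DS10}. Their super-potentials are subharmonic
in $t$, or identically $-\infty$.

\medskip\noindent
$\bullet$ {\bf Lelong-Jensen inequality.} Let $\Gamma$ be an analytic set
of pure dimension 2 in the ball $\{\|\zeta\|<\rho\}$ of $\C^l$, with
$0\in\Gamma$. If $\phi\geq 0$ is continuous and p.s.h. on this ball, then
\cite[Ch. III]{Demailly}
\begin{equation}\label{eq_lelong}
\int_\Gamma\phi\,(\ddc\|\zeta\|^2)^2\geq\rho^4\phi(0).
\end{equation}
This bound does not depend on $l$.

\section{A structural disc of currents}\label{section_disc}

We first describe the degrees of the iterates of $g_c$. We then compare a
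parameter of Liouville type with a resonant one, and deduce the estimate
on masses which is the core of the paper.

\subsection{Resonances and degrees}\label{section_resonance}

The inverse of $g_c$ is conjugate to $g_c$ by $(x,y)\mapsto(y,x)$. The
only indeterminacy point of $g_c$ is $I^+:=[1:0:0]$, and that of
$g_c^{-1}$ is $I^-:=[0:1:0]$. The Jacobian of $f_c$ is a non-zero
constant times $y^6$. So $\{y=0\}$ is the only curve contracted by $g_c$,
and its image is $I^-$.

Outside their indeterminacy points, $g_c^{\pm1}$ act on the line
$\{z=0\}$ as $A_c^{\pm1}$, where
$$A_c[x:y]:=[y:cy-x].$$
Note that $A_c(I^+)=I^-$. For $c=2\cos\pi\theta$, the map $A_c$ preserves
the real projective line. It is conjugate there to a rotation of angle
$2\pi\theta$, by a conjugacy depending continuously on $c$.

\begin{lemma}\label{lemma_degree}
If $c\in(-2,2)$ is not resonant, then $\deg g_c^{\pm m}=3^m$ for every
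$m\geq 0$. If $c$ is resonant of order $n$, then
$$\deg g_c^m\leq e^{-n}3^m\quad\mbox{for}\quad m\geq m_n:=n(n+1)3^{n+1}.$$
\end{lemma}
\proof
The components of $f_c^m$ have a common factor exactly when some curve
reaches $I^+$ in fewer than $m$ steps. Such a curve is first contracted
to $I^-$. When $c$ is not resonant, the orbit of $I^-$ avoids $I^+$. This
gives the first assertion.

If $c$ is resonant of order $n$, then $g_c^{n-1}(I^-)=I^+$, so
$f_c^{n+1}$ vanishes on $\{y=0\}$. Hence
$\deg g_c^{n+1}\leq 3^{n+1}-1$. Degrees are submultiplicative, so for
$m\geq m_n$ we get
$3^{-m}\deg g_c^m\leq(1-3^{-n-1})^{n3^{n+1}}\leq e^{-n}$.
\endproof

For $c$ not resonant, the dynamical degrees of $g_c$ are therefore
$1,3,1$. The map $f_c$ has degree 3 on generic lines through the origin.
By (\ref{eq_product}), its dynamical degrees are $1,3,9,3$. In the same
way, those of $\Phi$ are $1,3,6,2$.

\subsection{Deformation from a resonant parameter}

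For $|c|<3$, define
$$u_{c,m}([\xi]):=3^{-m}\log\|f_c^m(\xi)\|-\log\|\xi\|.$$
These functions are continuous with values in $[-\infty,0]$ and are
jointly $\omega$-p.s.h. in $(c,q)$. So the currents
$\omega+\ddc u_{c,m}$ form a structural disc. As $m$ grows, $u_{c,m}$
decreases to a function $u_c$. For $c\in(-2,2)$ not resonant,
$\omega+\ddc u_c$ is the Green current of $g_c$ \cite{Sibony}.

Fix $c$. For $v$ continuous and $\omega$-p.s.h., put
\begin{equation}\label{eq_iterate}
\Lc^mv:=u_m+3^{-m}v\circ g^m=\sum_{i=0}^{m-1}3^{-i}u_1\circ g^i+3^{-m}v\circ g^m,
\end{equation}
with the value $-\infty$ where $u_m=-\infty$. This is the analogue of the
identity for super-potentials in \cite[Lemma 4.2.3]{DS10}. The function
$\Lc^mv$ is $\omega$-p.s.h., and on $\{u_m>-\infty\}$ we have
$$\omega+\ddc\Lc^mv=3^{-m}(g^m)^*(\omega+\ddc v).$$

\begin{proposition}\label{prop_deformation}
Let $c$ be of Liouville type and $C_0:=2C_1+1$. For all $\eta>0$ and
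$D>0$, there are an integer $N_0$, a number $\beta\in[1-\eta,1]$ and a
continuous function $\psi:\P^2\to[-\infty,0]$ such that
$$\ddc\psi=-\beta\omega\ \mbox{ on }\{\psi>-\infty\}
\quad\mbox{and}\quad u_{c,N_0}\leq\max(\psi,-D)+C_0.$$
\end{proposition}
\proof
Take $j/n$ satisfying (\ref{eq_liouville}) with $n$ large. Put
$c_0:=2\cos(\pi j/n)$ and $N_0:=m_n$. Write $f_{c_0}^{N_0}=PH$, where $P$
is a homogeneous polynomial and the components of $H$ have no common
factor. By Lemma \ref{lemma_degree}, $\beta:=3^{-N_0}\deg P$ is at least
$1-e^{-n}\geq 1-\eta$. Define
$$\psi:=3^{-N_0}\log{|P(\xi)|\over\|\xi\|^{\deg P}}\quad\mbox{and}\quad
\psi':=3^{-N_0}\log{\|H(\xi)\|\over\|\xi\|^{\deg H}},$$
with $P$ normalized by $\max\psi=0$. Both functions are $\omega$-p.s.h.
and $\psi+\psi'=u_{c_0,N_0}\leq 0$. Using (\ref{eq_mean}) twice, we get
$$\max\psi'\leq C_1-\int\psi\,\omega^2\leq 2C_1.$$

We now move along the disc. For $\|\xi\|=1$, the map
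$t\mapsto f_t^{N_0}(\xi)$ is holomorphic and of norm at most 1 on
$\{|t|<3\}$. Cauchy's inequality gives
$\|f_c^{N_0}(\xi)\|\leq\|f_{c_0}^{N_0}(\xi)\|+|c-c_0|$. Therefore
$$u_{c,N_0}\leq\max\big(\psi+2C_1,\ 3^{-N_0}\log|c-c_0|\big)+1.$$
Finally, $\log|c-c_0|\leq\log 2\pi-\exp(4^n)$ and $N_0=o(4^n)$. So
$3^{-N_0}\log|c-c_0|\leq-D$ for $n$ large enough.
\endproof

\subsection{Loss of mass along orbits}

Here $c$ is of Liouville type. The important feature of the next
proposition is that $v'$ belongs to the same family as $v$.

\begin{proposition}\label{prop_loss}
Let $M\geq 1$ and $0<\vartheta<1$. There are an integer $N$ with
$3^{-N}\leq\vartheta$ and a family $\Fc$ of continuous $\omega$-p.s.h.
functions, containing $0$, with the following property. For every
$v\in\Fc$ and $m\geq N$, there is $v'\in\Fc$ such that
$$(g^m)^*(\omega+\ddc v)\leq 3^m\vartheta\,(\omega+\ddc v')
\quad\mbox{on the open set }\{u_m>-M\}.$$
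\end{proposition}
\proof
Define
$$\eta:={\vartheta\over 2},\qquad D:={M+C_0+3\over\eta},\qquad
M_1:={M+C_0+2\over\vartheta}.$$
Let $\Fc$ be the family of continuous $\omega$-p.s.h. functions with
values in $[-M_1,0]$. Let $N_0,\beta,\psi$ be given by Proposition
\ref{prop_deformation}, and choose $N\geq N_0$ with $3^N\geq M_1$. In
particular, $3^{-N}\leq\vartheta$.

Consider $v\in\Fc$, $m\geq N$ and $V:=\Lc^mv$. By (\ref{eq_iterate}),
\begin{equation}\label{eq_V}
u_m-1\leq V\leq u_m\leq u_{N_0}\leq\max(\psi,-D)+C_0.
\end{equation}
On $\{\psi>-\infty\}$, put $V':=V-(1-\eta)\psi$. Since
$(1-\eta)\beta\geq 1-\vartheta$, we have there
\begin{equation}\label{eq_curvature}
\vartheta\omega+\ddc V'=\big(\vartheta+(1-\eta)\beta\big)\omega+\ddc V
\geq\omega+\ddc V\geq 0.
\end{equation}
On $\{\psi\geq-D\}$, (\ref{eq_V}) gives $V'\leq\eta\psi+C_0\leq C_0$. By
the choice of $D$, it follows that $V'<-M-2$ on
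$\{-D\leq\psi<-D+1/\eta\}$. So the function
$$V'':=\begin{cases}\max(V',-M-2)&\mbox{on }\{\psi>-D\}\\
-M-2&\mbox{on }\{\psi<-D+1/\eta\}\end{cases}$$
is well-defined, continuous and $\vartheta\omega$-p.s.h. on $\P^2$. Its
values are in $[-M-2,C_0]$. Hence $v':=\vartheta^{-1}(V''-C_0)$ belongs
to $\Fc$.

At a point where $u_m>-M$, (\ref{eq_V}) implies $\psi>-D$ and
$V'\geq V>-M-1$. So $V''=V'$ on $\{u_m>-M\}$, and the proposition follows
from (\ref{eq_curvature}).
\endproof

Let $U_n$ be the Zariski open set of points $q$ such that
$q,g(q),\ldots,g^n(q)$ lie outside $\{xyz=0\}$. The maps $g^i$,
$0\leq i\leq n$, are holomorphic and injective on $U_n$.

\begin{corollary}\label{cor_loss}
Let $M,\vartheta,N$ be as above and $0\leq a<b\leq n$. Let
$i_1<\cdots<i_s$ be multiples of $N$ in $[a,b-N]$, with $s\geq 0$. Define
$$E:=\big\{q\in U_n,\quad u_n(g^{i_l}(q))>-M\ \mbox{ for }1\leq l\leq s\big\}.$$
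Then
$$\int_E(g^a)^*\omega\wedge(g^b)^*\omega\leq 3^{b-a}\vartheta^s.$$
\end{corollary}
\proof
Put $i_{s+1}:=b$ and $v_{s+1}:=0$. By decreasing induction, let $v_l$ be
the function given by Proposition \ref{prop_loss} for $v=v_{l+1}$ and
$m=i_{l+1}-i_l$. Since $u_m\geq u_n$, we have on the open set $E$
$$(g^{i_{l+1}})^*(\omega+\ddc v_{l+1})\leq
3^{i_{l+1}-i_l}\vartheta\,(g^{i_l})^*(\omega+\ddc v_l).$$
Combining these inequalities gives
$(g^b)^*\omega\leq 3^{b-a}\vartheta^s(g^a)^*S$ on $E$, where
$S:=\omega+\ddc\Lc^{i_1-a}v_1$ is positive closed of mass 1. As $g^a$ is
injective on $E$, the measure $(g^a)^*(\omega\wedge S)$ has mass at most
1 there.
\endproof

\section{Entropy of invariant measures}\label{section_entropy}

We now turn the loss of mass into a loss of entropy, first in $\P^2$ and
then in higher dimension.

\subsection{Measures on the projective plane}

We follow Gromov's comparison of entropy with the volume of graphs
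\cite{Gromov}. The condition $u\geq-M$ does not pass to neighbouring
orbits. For this reason, we measure the volume with a p.s.h. weight.

\medskip\noindent
{\bf Proof of Theorem B.} Choose $M\geq 1$ with
$\nu\{u\geq-M\}\geq 3/4$. Let $N$ be given by Proposition \ref{prop_loss}
for $20M$ instead of $M$ and for $\vartheta:=e^{-24}$. We will show that
\begin{equation}\label{eq_gap}
h(\nu)\leq\log 3-3/N.
\end{equation}

Let $r$ be a multiple of 4, $n:=rN$ and $J:=\{0,N,\ldots,(r-1)N\}$. Let
$Y_n$ be the set of points $q$ with well-defined orbit such that
$u(g^i(q))\geq-M$ for at least $r/2$ indices $i\in J$. By invariance of
$\nu$ and Markov's inequality, $\nu(Y_n)\geq 1/2$.

Fix $0<\epsilon<1$ and an $(n,\epsilon)$-separated subset of $Y_n$ of
maximal cardinality $s_n(\epsilon)$. There are a part $Z$ of this subset
and a set $J'\subset J$ such that
$$\#Z\geq 2^{-r}s_n(\epsilon),\qquad\#J'=r/2,\qquad
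u(g^i(q))\geq-M\ \mbox{ for }q\in Z,\ i\in J'.$$
Define
$$W:=\exp\Big({1\over M}\sum_{i\in J'}u_n\circ g^i\Big)\leq 1
\quad\mbox{and}\quad
K:=\int_{U_n}W\Big(\sum_{i=0}^n(g^i)^*\omega\Big)^2.$$

We first bound $K$ from below. We can view $K$ as an integral on the
closure $\Gamma$ of the graph of $(g,\ldots,g^n)$ in $(\P^2)^{n+1}$. For
$q\in Z$, take on the factor of index $i$ an affine chart $\zeta_i$
centered at $g^i(q)$ in which
$\omega={1\over2}\ddc\log(1+\|\zeta_i\|^2)$. Put
$\zeta:=(\zeta_0,\ldots,\zeta_n)$. If $0<\rho<1$ is small enough,
depending only on $\epsilon$, the balls $\{\|\zeta\|<\rho\}$ attached to
the points of $Z$ are disjoint. On such a ball, the function
$$\phi:=\exp\Big({1\over M}\sum_{i\in J'}
\Big[u_n(\zeta_i)+{1\over2}\log(1+\|\zeta_i\|^2)\Big]\Big)$$
is continuous and p.s.h. Since $u_n\geq u$, we have
$\phi(0)\geq e^{-r/2}$. Moreover, $\phi\leq 2W$ on $\Gamma$ and
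$\ddc\|\zeta_i\|^2\leq 8\omega$. Inequality (\ref{eq_lelong}) gives
\begin{equation}\label{eq_K_lower}
128\,K\geq\rho^4e^{-r/2}\,2^{-r}s_n(\epsilon).
\end{equation}

Next, we show that for $0\leq a\leq b\leq n$
\begin{equation}\label{eq_K_upper}
\int_{U_n}W\,(g^a)^*\omega\wedge(g^b)^*\omega\leq 2\cdot 3^{n+2N}e^{-5r}.
\end{equation}
If $a=b$, the integral is at most 1, which suffices because
$3^N\geq e^{24}$. Assume $a<b$. On the set where $u_n\circ g^i\leq-20M$
for at least $r/4$ indices $i\in J'$, we have $W\leq e^{-5r}$. This set
contributes at most $3^ne^{-5r}$.

Its complement is covered by at most $2^r$ sets of the form
$$\big\{q\in U_n,\quad u_n(g^i(q))>-20M\ \mbox{ for }i\in J''\big\},
\qquad J''\subset J',\quad\#J''=r/4.$$
Let $s$ be the number of elements of $J''$ in $[a,b-N]$. At most
$2+(n-b+a)/N$ elements of $J$ lie outside this interval. Hence
$b-a\leq n+2N-N(r/4-s)$. By Corollary \ref{cor_loss} and since
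$3^{-N}\leq\vartheta$, each of these sets contributes at most
$$3^{b-a}\vartheta^s\leq 3^{n+2N}\vartheta^{r/4}=3^{n+2N}e^{-6r}.$$
As $2^re^{-6r}\leq e^{-5r}$, we obtain (\ref{eq_K_upper}).

Summing over $a,b$ and comparing with (\ref{eq_K_lower}) gives
$$s_n(\epsilon)\leq C(n+1)^2\,3^ne^{-3r},$$
where $C$ depends only on $\epsilon$ and $N$. Since $r=n/N$, inequality
(\ref{eq_gap}) follows from (\ref{eq_katok}). \hfill$\square$

\subsection{Homogeneous maps and their birational models}

\begin{lemma}\label{lemma_lift}
Let $c\in(-2,2)$ and let $\nu$ be an invariant measure of $f$ on
$\C^3\setminus\{0\}$. Then its projection $\overline\nu$ on $\P^2$ is an
invariant measure of $g$ carried by $\{u>-\infty\}$, and
$$h(\nu)\leq h(\overline\nu)+\log 3.$$
Conversely, every invariant measure of $g$ carried by $\{u>-\infty\}$ is
the projection of such a $\nu$ for which equality holds.
\end{lemma}
\proof
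The sequence $3^{-m}\log\|f^m(\xi)\|$ converges to
$G(\xi):=u([\xi])+\log\|\xi\|$, and $G\circ f=3G$. By Poincar\'e
recurrence, $G=0$ $\nu$-almost everywhere. The set $\{G=0\}$ is a union
of circles, one over each point of $\{u>-\infty\}$. Note that
$u(I^+)=-\infty$. Choose a Borel section $\sigma$ of this family of
circles. For $|s|=1$ we have
$$f(s\sigma(q))=\tau(q)s^3\sigma(g(q))\quad\mbox{with}\quad|\tau(q)|=1.$$
Both assertions now follow from (\ref{eq_skew}).
\endproof

\begin{lemma}\label{lemma_subvariety}
Assume that $c\in(-2,2)$ is not resonant. Let $f'$ be a rational self-map
of a smooth projective threefold, birationally conjugate to $f$. If an
ergodic invariant measure $\nu$ of $f'$ has mass on a hypersurface, then
$h(\nu)\leq\log 3$.
\end{lemma}
\proof
Consider an irreducible subvariety of positive measure and of minimal
dimension. Its successive images have the same dimension and at least the
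same measure. Two distinct ones meet in a null set. So there are finitely
many of them, and by ergodicity $\nu$ is carried by a periodic cycle of
such subvarieties. Let $l$ be the period and $Y$ any member of the cycle.
Then $\varphi:=(f')^l_{|Y}$ is a dominant rational self-map of $Y$. By
(\ref{eq_upper}), applied on a desingularization of $Y$, it is enough to
bound the dynamical degrees of $\varphi$ by $3^l$.

Let $H$ be a general very ample divisor of the threefold. Since
$d_1(f')=3$, the class of its pull-back by $(f')^{lm}$ has norm at most
$(3+o(1))^{lm}$. This pull-back does not contain $Y$, and its restriction
to $Y$ dominates $(\varphi^m)^*H$. Hence $d_1(\varphi)\leq 3^l$.

If $\dim Y=2$, then $d_2(\varphi)$ is the degree of $\varphi$. It is the
residue degree of the valuation ${\rm ord}_Y$ in the extension of
function fields defined by $(f')^l$. So it is at most the degree $3^l$ of
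this extension.
\endproof

\noindent
{\bf Proof of the first assertion of Theorem A.} It is enough to consider
an ergodic measure $\nu$. By Lemma \ref{lemma_subvariety}, we can assume
that it has no mass on hypersurfaces. The birational conjugacy then
identifies it with an ergodic measure of $f$ on $\C^3\setminus\{0\}$.
Lemma \ref{lemma_lift} and Theorem B give
$h(\nu)\leq h(\overline\nu)+\log 3<\log 9$. \hfill$\square$

\begin{corollary}\label{cor_birational}
In every dimension $k\geq 3$, there is a cohomologically hyperbolic
polynomial map of $\C^k$ such that no invariant measure without mass on
hypersurfaces has entropy $\log\max_s d_s$. For $k=4$, it can be chosen
birational.
\end{corollary}
\proof
Let $c$ be of Liouville type. Take the product of $f$ with $k-3$ copies
of $w\mapsto w^2$. By (\ref{eq_product}), $d_{k-1}=9\cdot 2^{k-3}$ is
strictly larger than the other degrees. The entropy of an invariant
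measure is at most the sum of the entropies of its marginals. This gives
the first assertion.

For the second one, consider
$$B(\xi,w):=\big(wf(\xi),\,wz^2\big)\quad\mbox{and}\quad
Q:=\begin{pmatrix}3&1\\2&1\end{pmatrix}.$$
The map $B$ is semi-conjugate to $g$. On generic fibers it is, up to
multiplicative constants, the monomial map of matrix $Q$. This matrix has
determinant 1 and eigenvalues $\lambda^{\pm1}$, where
$\lambda:=2+\sqrt3$. So $B$ is birational, with dynamical degrees
$1,\lambda,3\lambda,\lambda,1$.

Let $\nu$ be ergodic with no mass on hypersurfaces, and let
$\overline\nu$ be its projection on $\P^2$. The vector
$X:=(\log\|\xi\|,\log|w|)$ satisfies
$$X\circ B=QX+\gamma(q),\qquad
\gamma:=\big(3u_1,\ 2\log(|z|/\|\xi\|)\big).$$
Let $\kappa$ be a linear form with positive coefficients such that
$\kappa\circ Q=\lambda\kappa$. By invariance,
$\lambda^{-m}\kappa(X\circ B^m)$ tends to 0 in probability. As both
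components of $\gamma$ are non-positive, we get almost everywhere
$$\kappa(X)=-\sum_{i\geq0}\lambda^{-i-1}\kappa(\gamma\circ g^i).$$
In particular, $V:=1-\sum_{i\geq0}\lambda^{-i}u_1\circ g^i$ is finite
$\overline\nu$-almost everywhere. We have $V\circ g\leq\lambda V$. By
Birkhoff's theorem applied to $\log V\circ g-\log V$, the sequence
$i^{-1}\log V\circ g^i$ converges, and its limit is 0 by recurrence.
Since $|u_1|\leq V$, the series $u=\sum 3^{-i}u_1\circ g^i$ converges
almost everywhere. Theorem B gives $h(\overline\nu)<\log3$.

The above formula shows that $\kappa(X)$ is a measurable function of $q$.
Using $B^{-1}$, the other eigen-coordinate of $X$ is likewise a limit in
probability of functions of $q$. So $\nu$ is carried by a torus extension
of $g$ with linear part $Q$. By (\ref{eq_skew}),
$h(\nu)<\log(3\lambda)$.
\endproof

\subsection{Automorphisms and measures of large entropy}

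We use the following theorem of Bedford-Kim \cite{BK}. If $c_0$ is
resonant of even order $n\geq4$, then $g_{c_0}$ lifts to an automorphism
$\widehat g$ of a blow-up $\widehat X$ of $\P^2$. Its entropy is
$\log\lambda_n$, where $\lambda_n$ is the largest root of
$$t^n-2(t^{n-1}+\cdots+t)+1.$$
We have $\lambda_n\to3$ as $n\to\infty$.

\begin{proposition}\label{prop_horseshoe}
Let $c_0$ be as above and $\delta>0$. For real $c$ close enough to $c_0$,
the map $f_c$ has an invariant measure in $\C^3$ of entropy larger than
$\log(3\lambda_n)-\delta$.
\end{proposition}
\proof
By \cite[Th. 4.4.2]{DS10}, see also \cite{Cantat}, $\widehat g$ has an
ergodic hyperbolic measure $\mu$ of entropy $\log\lambda_n$ with
H\"older continuous super-potentials. Quasi-p.s.h. functions are then
$\mu$-integrable \cite[Prop. 3.4.4]{DS10}. Let $E\subset\widehat X$ be
the union of the exceptional curves and the preimage of $\{xyz=0\}$. The
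function $\log\dist(\cdot,E)$ is $\mu$-integrable. Let $\chi$ be as in
Theorem \ref{th_katok}. By the Borel-Cantelli lemma, the set
$$Y:=\big\{q,\quad\dist(\widehat g^i(q),E)\geq\rho e^{-\chi|i|}
\ \mbox{ for all }i\in\Z\big\}$$
has positive measure for some $\rho>0$.

Apply Theorem \ref{th_katok} with $\epsilon<\min(\rho,\delta)$. If $q$
and $\widehat g^m(q)$ are in $Y$, then
$\dist(\widehat g^i(q),E)\geq\rho e^{-\chi\min(i,m-i)}$ for
$0\leq i\leq m$. So $\Lambda$ avoids $E$, and it is a compact hyperbolic
set of $g_{c_0}$ in $(\C^*)^2$. By structural stability
\cite[Th. 18.2.1]{KH}, for $c$ near $c_0$ the map $g_c$ has a compact
invariant set in $(\C^*)^2$ with the same entropy. This set carries an
invariant measure of entropy larger than $\log\lambda_n-\delta$, and
$u_c$ is bounded on it. We conclude with Lemma \ref{lemma_lift}.
\endproof

\noindent
{\bf End of the proof of Theorem A.} For every $n_0$, the resonant
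parameters of even order $n\geq n_0$ are dense in $(-2,2)$. By
Proposition \ref{prop_horseshoe}, for each $\delta>0$ there is a dense
open set of parameters for which $f_c$ has a measure of entropy larger
than $\log9-\delta$. Baire's theorem and (\ref{eq_upper}) give the second
assertion.

For the last one, consider the function $c\mapsto u_c(I^-)$ on
$\{|c|<3\}$. It is the super-potential of the Green current, evaluated at
the Dirac mass at $I^-$, and is a decreasing limit of subharmonic
functions. For $c=5/2$, the orbit of $I^-$ avoids $I^+$ and tends to
$[1:2:0]$, so the function is finite there. Hence it is finite outside a
polar set.

By Lojasiewicz's inequality, $u_1$ is comparable to
$\log\dist(\cdot,I^+)$ near $I^+$. So, outside this polar set,
$$\sum_{m\geq0}3^{-m}\log\dist(g^m(I^-),I^+)>-\infty.$$
Under this condition, Bedford-Diller constructed an invariant measure of
$g$ which integrates $\log\dist(\cdot,I^+)$ \cite{BD}, and Dujardin
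proved that its entropy is $\log3$ \cite{Dujardin}. This measure
integrates $u$. Lemma \ref{lemma_lift} lifts it to a measure of entropy
$\log9$. \hfill$\square$

\section{Non-existence of Green currents}\label{section_green}

In this section we prove Theorem C. Resonances will push the mass of
$S_m$ towards $\{w=\infty\}$ or towards $\{w=0\}$, according to the
position of $\ell_1$ and $\ell_2$.

\subsection{Reduction to an integral on the plane}

Let $\Pc$ be the set of triples $(c,\ell_1,\ell_2)$ with $c\in(-2,2)$ not
resonant and $\ell_1,\ell_2$ non-zero real linear forms. This is a Baire
space. For such a triple,
$$\Phi^m(q,w)=\big(g^m(q),R_m(q)w^{2^m}\big)\quad\mbox{with}\quad
R_m:=\prod_{i=0}^{m-1}\Big({\ell_1\over\ell_2}\circ g^i\Big)^{2^{m-1-i}}.$$
The current $S_m$ is an $L^1$ form. Integration along the fibers gives
$\langle S_m,\omega\rangle=2\cdot6^m$. On the preimage of a general line
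by $g^m$, the function $R_m$ has degree at most
$\sum_{i<m}2^{m-1-i}3^{m-i}\leq6^m$. Hence
$\langle S_m,\omega'\rangle\leq1+2\cdot6^m$, and
\begin{equation}\label{eq_mass}
2\cdot6^m\leq\|S_m\|\leq5\cdot6^m.
\end{equation}

Consider the probability measure
$\sigma_{c,m}:=3^{-m}(g_c^m)^*\omega\wedge\omega$ and the smooth function
$\phi(w):=|w|^2/(1+|w|^2)$ on $\P^1$. Integration along the fibers also
gives
$$a_m:={\langle S_m,\phi\,\omega\rangle\over\langle S_m,\omega\rangle}
=\int\kappa_m(R_m)\,d\sigma_{c,m},$$
where
$$\kappa_m(R):=\int_{\P^1}\phi\big(|w/R|^{2^{-m}}\big)\,\omega'(w).$$
The function $\kappa_m:\P^1\to[0,1]$ is continuous, with $\kappa_m(0)=1$
and $\kappa_m(\infty)=0$. Along a convergent sequence in $\Pc$, the
densities of $\sigma_{c,m}$ converge almost everywhere and have integral
1, so they converge in $L^1$. It follows that $a_m$ is continuous on
$\Pc$.

\subsection{Oscillation of the pull-backs}

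\begin{lemma}\label{lemma_dense}
For every $m_0$, the open sets $\bigcup_{m\geq m_0}\{a_m>2/3\}$ and
$\bigcup_{m\geq m_0}\{a_m<1/3\}$ are dense in $\Pc$.
\end{lemma}
\proof
Exchanging $\ell_1$ and $\ell_2$ replaces $a_m$ by $1-a_m$, so we only
treat the first set. Let $\Omega_0$ be an open interval in $(-2,2)$, and
let $\Omega_1,\Omega_2$ be non-empty open sets of real linear forms.

Choose a resonant $c_0\in\Omega_0$ of large order $n$. Let $O$ be the
orbit of $I^+$ under $A_{c_0}$. It can be made arbitrarily dense in the
real line at infinity. So there is $\ell_1\in\Omega_1$ which vanishes at
a point of $O$. By Lemma \ref{lemma_degree}, we can fix $m\geq m_0$ with
$\deg g_{c_0}^m\leq3^m/4$.

Take non-resonant parameters $c_l\to c_0$. Let $\widehat\sigma_l$ be the
image of $\sigma_{c_l,m}$ in $(\P^2)^{m+1}$ by the map
$q\mapsto(q,g_{c_l}(q),\ldots,g_{c_l}^m(q))$. After extraction,
$\widehat\sigma_l$ converges to a probability measure $\widehat\sigma$.
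Let $Z$ be the set of $(q_0,\ldots,q_m)$ such that $q_i=I^+$ for some
$i<m$.

We claim that $\widehat\sigma(Z)\geq3/4$. Fix $\delta>0$ and consider the
points $q$ with $\dist(g_{c_l}^i(q),I^+)>\delta$ for all $i<m$. For $l$
large, they lie in a fixed compact set near which $g_{c_l}^m$ converges
smoothly to $g_{c_0}^m$. Hence
$$\widehat\sigma\big\{\dist(q_i,I^+)>\delta\mbox{ for all }i<m\big\}
\leq3^{-m}\deg g_{c_0}^m\leq1/4.$$
Letting $\delta$ tend to 0 gives the claim.

On the support of $\widehat\sigma$, we have $q_{i-1}=g_{c_0}^{-1}(q_i)$
whenever $q_i\not=I^-$. Starting from $q_i=I^+$ and going backward, we
see that either $q_0\in O$, or the points $q_0,\ldots,q_i$ include the
whole of $O$. The first marginal of $\widehat\sigma$ is the trace measure
of a positive closed $(1,1)$-current, so it has no atom. Therefore, at
$\widehat\sigma$-almost every point of $Z$, we have $\ell_1(q_i)=0$ for
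some $i<m$.

By Fubini's theorem, we can choose $\ell_2\in\Omega_2$ with
$\widehat\sigma\{\ell_2(q_i)=0\}=0$ for all $i$. The function
$R:=\prod_{i<m}(\ell_1(q_i)/\ell_2(q_i))^{2^{m-1-i}}$ is then continuous
on an open set of full measure, and vanishes almost everywhere on $Z$. We
obtain
$$\lim_{l\to\infty}a_m(c_l,\ell_1,\ell_2)
=\int\kappa_m(R)\,d\widehat\sigma\geq3/4.$$
The lemma follows.
\endproof

\noindent
{\bf End of the proof of Theorem C.} The dynamical degrees were computed
in Section \ref{section_resonance}, and the mass is given by
(\ref{eq_mass}). By Lemma \ref{lemma_dense}, on a dense $G_\delta$ subset
of $\Pc$ we have $\limsup a_m\geq2/3$ and $\liminf a_m\leq1/3$. Suppose
that $S_m/\|S_m\|$ converges to a current $S$ for such a triple. By
(\ref{eq_mass}), $\langle S,\omega\rangle\geq2/5$. So $a_m$ converges to
$\langle S,\phi\,\omega\rangle/\langle S,\omega\rangle$, which is
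impossible. \hfill$\square$

\end{document}
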